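# Right-angled Artin groups with homeomorphic asymptotic cones embed in each other

Claude

*Autonomous unpublished manuscript*

**Abstract.** Casals-Ruiz conjectured that if two right-angled Artin groups are quasi-isometric, then each defining graph is an induced subgraph of the extension graph of the other. We prove this for all finite graphs, assuming only that the groups have homeomorphic asymptotic cones. We also show that right-angled Artin groups with finite outer automorphism groups and homeomorphic asymptotic cones are isomorphic.

## 1. Introduction

Let $A_\Gamma$ be the right-angled Artin group (RAAG) on a finite simplicial graph $\Gamma$. The *extension graph* $\Gamma^e$ of Kim and Koberda [KK] has the conjugates of the generators as vertices. Two distinct vertices are adjacent when they commute. We write $\Gamma\le\Delta$ if $\Gamma$ is isomorphic to an induced subgraph of $\Delta$.

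Casals-Ruiz [CR, Conjecture 1] conjectured that if $A_\Gamma$ and $A_\Delta$ are quasi-isometric, then $\Gamma\le\Delta^e$ and $\Delta\le\Gamma^e$. The best previous results that we know of are the following.

* The main theorem of [CR] gives the conjecture when both graphs are triangle-built, both are atomic, or both are $n$-trees. It relies on quasi-isometric classifications, notably [BKS, BJN].
* Huang proved that a quasi-isometry forces $\Gamma^e\cong\Delta^e$ if one group has finite outer automorphism group [H1], or if neither admits a non-adjacent transvection [H2]. This stronger conclusion fails in general [H1].
* Bader, Bensaid and Petyt [BBP] showed that quasi-isometric embeddings between RAAGs of equal dimension induce graph embeddings $\Gamma^e\to\Delta^e$, not necessarily as induced subgraphs. They assume branching conditions on $\Gamma$ and an excluded subgraph in $\Delta$. Their work also gives the quasi-isometry invariance of coherence among two-dimensional RAAGs.

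We remove all restrictions on the graphs, and replace the quasi-isometry by a purely topological hypothesis.

**Theorem A.** *Let $\Gamma,\Delta$ be finite graphs. If some asymptotic cone of $A_\Gamma$ is homeomorphic to some asymptotic cone of $A_\Delta$, then $\Gamma\le\Delta^e$ and $\Delta\le\Gamma^e$.*

**Theorem B.** *If in addition $\operatorname{Out}(A_\Gamma)$ is finite, then $\Gamma\le\Delta$. Hence two RAAGs with finite outer automorphism groups and homeomorphic asymptotic cones are isomorphic.*

For quasi-isometric groups, the last assertion is due to Bestvina, Kleiner and Sageev in the atomic case [BKS], and to Huang in general [H1].

**Corollary C.** *The conjecture of Casals-Ruiz holds. If two RAAGs are quasi-isometric, each is isomorphic to a retract of a finite-index subgroup of the other. In particular they have the same subgroups up to isomorphism, and coherence is a quasi-isometry invariant among all RAAGs.*

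*Proof.* A quasi-isometry induces a homeomorphism of asymptotic cones, so Theorem A applies. By [KK] (see also [CR, Lemma 1]), a finite induced subgraph of $\Delta^e$ is an induced subgraph of a graph obtained from $\Delta$ by repeatedly doubling along vertex stars. Each doubling gives a subgroup of index two, and induced subgraphs give retracts. ∎

This also answers the commensurability question of [CR, §5]. That section further asks whether mutual embeddability in extension graphs is equivalent to having bilipschitz asymptotic cones. Theorem A proves one implication, and Section 8 disproves the other. Section 8 also shows that the converse of the conjecture, asserted for three classes in the main theorem of [CR], fails for two of them.

**Method.** We adapt Huang's stable subgraphs [H1, §3] from quasi-isometries to homeomorphisms of cones. Lemma 3.1 and Theorem 5.1 are modelled on his results. The geometric input is a local study of minimal intersections of top-dimensional flats, in the spirit of [BKS, H0]. A homeomorphism need not send a standard line to a standard line, but it does send a canonical hull of the line to a standard set. We obtain the graph embedding by choosing lines in general position inside these images.

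## 2. Preliminaries

### 2.1. Parabolic subgroups

We identify induced subgraphs with their vertex sets. For $\Lambda\subset\Gamma$, let $\Lambda^\perp$ be the set of vertices adjacent to every vertex of $\Lambda$. Put $\operatorname{lk}(v)=\{v\}^\perp$ and $\operatorname{st}(v)=\{v\}\cup\operatorname{lk}(v)$.

A graph is *a join* if it is the join of two nonempty graphs. It is *irreducible* if it has at least two vertices and is not a join. Every graph decomposes uniquely as $Z(\Gamma)*\Gamma_1*\dots*\Gamma_k$, where $Z(\Gamma)$ is a possibly empty clique and the $\Gamma_j$ are irreducible.

The Cayley graph of $A_\Gamma$ is the 1-skeleton of a CAT(0) cube complex, and we use its word metric. A *standard coset* $C=gA_\Lambda$ is convex. Its stabiliser is the *parabolic subgroup* $P_C=gA_\Lambda g^{-1}$. Both have *type* $\Lambda$. The hyperplane dual to the edge $(g,gv)$ has *label* $gvg^{-1}\in\Gamma^e$. We use the following standard facts; see [AM, §3] and [H1, §§2–3].

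**(P1)** Intersections of parabolic subgroups are parabolic. A parabolic subgroup contained in $A_\Lambda$ is conjugate in $A_\Lambda$ to $A_{\Lambda'}$ for some $\Lambda'\subset\Lambda$. The normaliser of $A_\Lambda$ is $A_{\Lambda\cup\Lambda^\perp}$, and its centraliser is $A_{Z(\Lambda)\cup\Lambda^\perp}$.

**(P2)** A hyperplane crosses a standard coset $C$ if and only if its label lies in $P_C$. Crossing hyperplanes have adjacent labels.

**(P3)** For standard cosets $C,D$, the nearest-point projection $\pi_C(D)$ is a standard coset with stabiliser $P_C\cap P_D$. Its points are at distance $d(C,D)$ from $D$, and $d(p,\pi_C(D))\le d(p,D)$ for $p\in C$.

### 2.2. Cones

A *cone* means an asymptotic cone $X=\lim_\omega(A_\Gamma,d/d_i)$ of a RAAG, where $\omega$ is a nonprincipal ultrafilter and $d_i\to\infty$. Its base point $o$ is represented by the identity. "Almost surely" (a.s.) refers to $\omega$. A sequence $r_i$ is *negligible* if $\lim_\omega r_i/d_i=0$. Throughout, $X$ is a cone of $A_\Gamma$ and $Y$ is a cone of $A_\Delta$.

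The space $X$ is a complete geodesic median metric space, whose rank is the clique number of $\Gamma$. Convexity refers to the intervals
$$[p,r]=\{q:d(p,q)+d(q,r)=d(p,r)\}.$$
The group $G$ of sequences $g=(g_i)$ with $|g_i|=O(d_i)$ acts transitively on $X$ by isometries. The exponent sum of a generator $v$ induces a 1-Lipschitz function $\chi_v:X\to\mathbb R$.

A *standard set* of type $\Lambda$ is a set $gX_\Lambda=\lim_\omega g_iA_\Lambda$ with $g\in G$. It is closed and convex, and is itself a cone of $A_\Lambda$. Its type is well defined: it consists of those $v$ for which $\chi_v$ is nonconstant on the set. A *standard line* is a standard set whose type is one vertex.

**Lemma 2.1.** *Let $K=\lim_\omega C_i$ and $L=\lim_\omega D_i$ be standard sets.*

(a) *If $K\cap L\ne\emptyset$, then $K\cap L$ is the standard set $\lim_\omega\pi_{C_i}(D_i)$.*

(b) *$K\subset L$ if and only if the sets meet and $P_{C_i}\le P_{D_i}$ a.s. In particular, the sequence $P_K=(P_{C_i})$ is a.s. determined by $K$, and nested standard sets of the same type are equal.*

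(c) *There is a finite set $F\subset K$, independent of $L$, such that $P_K\le P_L$ whenever $d(p,L)<1/2$ for all $p\in F$.*

*Proof.* Put $K_0=\lim_\omega\pi_{C_i}(D_i)$. Part (a) follows from (P3). By (P1) and (P3), $K_0$ has the type of $K$ if and only if $P_{C_i}\le P_{D_i}$ a.s., and in that case $K_0=K$. This gives (b).

For (c), choose $F$ so that $\chi_v(F)$ has diameter at least $1$ for every $v$ in the type of $K$. Since $d(p,K_0)\le d(p,L)<1/2$ on $F$, all these $\chi_v$ are nonconstant on $K_0$. ∎

Standard sets $K,L$ are *parallel* if $P_K=P_L$. By (P1), the parallels of $K=gX_\Lambda$ are the fibres $K\times\{t\}$ of
$$\mathcal N(K):=gX_{\Lambda\cup\Lambda^\perp}\cong K\times X_{\Lambda^\perp}.$$

Points $a,b\ne x$ are *orthogonal at $x$* if $x\in[a,b]$ and there is a *witness* $c$ with $a,b\in[x,c]$.

**Lemma 2.2.** *Let $n\ge2$, and let $S_1,\dots,S_n\subset X\setminus\{x\}$ be nonempty sets such that points of different $S_j$ are orthogonal at $x$. Then there are $g\in G$ with $go=x$ and a join $\Lambda_1*\dots*\Lambda_n\subset\Gamma$ such that $S_j\subset gX_{\Lambda_j}$ for all $j$.*

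*Proof.* By Lemma 2.1, chains of standard sets have bounded length. So there is a smallest standard set containing $S_j$, and it is also the smallest one containing some finite subset of $S_j$. We may therefore assume that the $S_j$ are finite.

Let $S$ consist of $x$, the sets $S_j$, and a witness for each pair of points from different $S_j$. Represent each $s\in S$ by a sequence $(s_i)$. Call a partition of $S$ into two nonempty parts *heavy* if the number of hyperplanes inducing it on the points $s_i$ is not negligible. Call those hyperplanes heavy as well. Only a negligible number of other hyperplanes separate two of the $s_i$.

If $p,q,r\in S$ and $q\in[p,r]$, no heavy partition separates $q$ from both $p$ and $r$. Let $a,b$ be orthogonal at $x$ with witness $c$, all in $S$. A heavy hyperplane separating $x_i$ from $a_i$ must then induce $\{x,b\}\,|\,\{a,c\}$. One separating $x_i$ from $b_i$ must induce $\{x,a\}\,|\,\{b,c\}$. Hence two such hyperplanes cross.

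For $\omega$-almost every $i$ we proceed as follows. Let $V_j\subset\Gamma^e$ be the set of labels of heavy hyperplanes separating $x_i$ from some $a_i$ with $a\in S_j$. These sets are nonempty and pairwise completely adjacent. For $j=1,\dots,n$ in turn, enlarge $V_j$ to the set $V_j'$ of all common neighbours of the other current sets.

The neighbours of $hvh^{-1}$ are the vertices lying in $hA_{\operatorname{lk}(v)}h^{-1}$. So, by (P1), $V_j'$ generates a parabolic subgroup $P_j$, and $P=P_1\times\dots\times P_n$ is parabolic of type $\Lambda_1*\dots*\Lambda_n$. The types are a.s. independent of $i$. Let $C_i$ be a standard coset with stabiliser $P$, and put $g_i=\pi_{C_i}(x_i)$.

Let $H$ be a hyperplane separating $x_i$ from $g_i$. It does not cross $C_i$, so its label is not in $P$. Suppose it separated $x_i$ from no $a_i$ with $a\in\bigcup S_j$. The heavy hyperplanes defining $V_2,\dots,V_n$ all cross $C_i$, so they would all cross $H$. Its label would then lie in $V_1'$, a contradiction.

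So $H$ separates $x_i$ from some such $a_i$, and it is not heavy because its label lies in no $V_j$. Thus $d(x_i,g_i)$ is negligible, and $go=x$.

Finally, let $a\in S_j$. The coset $g_iA_{\Lambda_j}$ has stabiliser $P_j$. A hyperplane separating $a_i$ from it therefore either separates $x_i$ from $g_i$, or separates $x_i$ from $a_i$ and is not heavy. Hence $a\in gX_{\Lambda_j}$. ∎

### 2.3. Two quoted theorems

A *block* in a median metric space is a convex subset isometric to a finite $\ell^1$-product of compact intervals.

**Theorem 2.3** (Bowditch [Bo, §4]). *Let $M$ be a complete median metric space of rank $n$.*

(a) *A closed subset of $M$ homeomorphic to $\mathbb R^n$ is a locally finite union of blocks.*

(b) *Let $D$ be a product of $n$ real trees in which every point has valence at least three. A continuous injection $D\to M$ with closed image preserves medians.*

In particular, $M$ contains no closed copy of $\mathbb R^m$ with $m>n$. Indeed, (a) applied to $M\times\mathbb R^{m-n}$ would make such a copy a locally finite union of blocks of dimension at most $n$.

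**Theorem 2.4** (Kapovich–Kleiner–Leeb). *Let $X=\mathbb R^a\times X_1\times\dots\times X_k$ and $Y=\mathbb R^b\times Y_1\times\dots\times Y_l$ be the splittings given by the join decompositions of $\Gamma$ and $\Delta$. If $f:X\to Y$ is a homeomorphism, then $a=b$ and $k=l$. After reindexing, there are homeomorphisms $f_j:X_j\to Y_j$ with $\mathrm{pr}_j\circ f=f_j\circ\mathrm{pr}_j$.*

This is the topological splitting theorem of [KKL, §5]. It applies because the cube complex of an irreducible graph has a periodic rank one geodesic [BC] and is not quasi-isometric to a line. Its cones are therefore "of type I" by [KKL, §4].

## 3. Stable sets

A standard set $K\subset X$ is *stable* if $f(K)$ is standard for every homeomorphism $f$ from $X$ onto a cone of any RAAG.

Such homeomorphisms send stable sets to stable sets. In particular, stability is $G$-invariant, so it depends only on the type. We call $\Lambda$ *stable in $X$* if $X_\Lambda$ is stable. Nonempty intersections of stable sets are stable. If $K$ is stable in $X$, and $L$ is stable in the cone $K$, then $L$ is stable in $X$.

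**Lemma 3.1.** *Let $K$ be a stable set of type $\Lambda$.*

(a) *If $u\notin\Lambda$, then $\Lambda\cap\operatorname{lk}(u)$ is stable.*

(b) *If $v\in\Lambda$ and $\operatorname{lk}(v)\subset\operatorname{st}(w)$, then $w\in\Lambda$.*

(c) *Every homeomorphism $f:X\to Y$ satisfies $f(\mathcal N(K))=\mathcal N(f(K))$. Hence $\Lambda\cup\Lambda^\perp$ is stable.*

*Proof.* (a) The constant sequence $u$ fixes $o$, and $A_\Lambda\cap uA_\Lambda u^{-1}=A_{\Lambda\cap\operatorname{lk}(u)}$. So $X_\Lambda\cap uX_\Lambda=X_{\Lambda\cap\operatorname{lk}(u)}$.

(b) Suppose $w\notin\Lambda$. The transvection $v\mapsto vw$ induces a homeomorphism $\tau$ of $X$. On $\tau(X_\Lambda)$, the functions $\chi_v$ and $\chi_w$ are equal and nonconstant. But a standard set whose type contains $v$ contains a line on which $\chi_v$ varies and $\chi_w$ is constant. So $\tau(X_\Lambda)$ is not standard, a contradiction.

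(c) For $t\in X_{\Lambda^\perp}$, the set $L_t=f(K\times\{t\})$ is standard. Choose $L=L_{t_0}$ whose type has the largest cardinality, and let $U=\{t:L_t\text{ is parallel to }L\}$.

The set $U$ is open. If $t_1\in U$ and $t$ is near $t_1$, then $P_{L_{t_1}}\le P_{L_t}$ by continuity and Lemma 2.1(c). Equality follows from the choice of $t_0$.

The set $U$ is also closed. Write $\mathcal N(L)=L\times Y'$. Suppose $t_r\to t$ and $L_{t_r}=L\times\{s_r\}$. Since $\mathcal N(L)$ is closed and $f$ is continuous, $s_r$ converges to some $s$, and $L_t\subset L\times\{s\}$. Continuity of $f^{-1}$ gives the reverse inclusion.

By connectedness, all the $L_t$ are parallel. Thus $f(\mathcal N(K))\subset\mathcal N(f(K))$. The same argument for $f^{-1}$ gives equality. ∎

## 4. Existence of stable sets

**Proposition 4.1.** *Every component of $\Gamma$ with at least two vertices contains a nonempty subgraph that is stable in $X$ and is either a clique or edgeless.*

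*Proof.* **Step 1: pieces.** Call $S\subset X$ *solid* if $|S|\ge2$ and $S\setminus\{p\}$ is path-connected for all $p\in X$. Standard sets of join type are solid, and so is any union of solid sets having two points in common. So each solid set lies in a unique maximal one, which we call a *piece*. A piece contains every solid set that meets it in two points. Homeomorphisms send pieces to pieces.

We claim that for each piece $W$ there are $g\in G$ and a component $\Gamma_0$ with at least two vertices such that
$$gX_\Lambda\subset W\subset gX_{\Gamma_0}\quad\text{for every join }\Lambda\subset\Gamma_0.\tag{1}$$

The union of $W$ with an arc whose endpoints lie in $W$ is solid. So $W$ contains every geodesic between its points, and is convex.

If $p,q\in[y,z]\subset W$ and $x$ is the median of $y,p,q$, then either $x\in\{p,q\}$, or $p,q$ are orthogonal at $x$ with witness $z$. If the second case never occurred, all intervals in $W$ would be arcs. Then $W$ would be a real tree, which is not solid.

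So Lemma 2.2 gives a standard set $gX_{\Lambda_1*\Lambda_2}$ meeting $W$ in two points, and hence lying in $W$. Let $\Gamma_0$ be the component containing its type. If $gX_v\subset W$ and $\Lambda$ is a join containing $v$, then $gX_\Lambda\subset W$. Connectedness of $\Gamma_0$ now gives the first inclusion in (1).

Let $\pi:X\to gX_{\Gamma_0}$ be the limit of the nearest-point projections. Since $A_{\Gamma_0}$ is a free factor, $\pi y\ne\pi z$ implies
$$d(y,z)=d(y,\pi y)+d(\pi y,\pi z)+d(\pi z,z).$$
So $\pi$ is locally constant off $gX_{\Gamma_0}$, and every path from a point $y\notin gX_{\Gamma_0}$ to $gX_{\Gamma_0}$ passes through $\pi y$. As $W$ is solid, the second inclusion follows.

Every component with at least two vertices arises in this way: take the piece containing the standard plane of one of its edges. Fix such a component $\Gamma_0$ and such a piece $W$. Let $n\ge2$ be the clique number of $\Gamma_0$.

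By (1) and Theorem 2.3, $n$ is the largest $m$ such that $W$ contains a closed subset of $X$ homeomorphic to $\mathbb R^m$. Thus homeomorphisms preserve $n$. We call these closed copies of $\mathbb R^n$ in $W$ *flats*. Theorem 2.3 applies to them with $M=gX_{\Gamma_0}$.

A *tree product* is a standard set $T_1\times\dots\times T_n\subset W$ of type $\Lambda_1*\dots*\Lambda_n$, with all $\Lambda_j$ nonempty. Each $\Lambda_j$ is edgeless. So $T_j$ is a line if $|\Lambda_j|=1$, and otherwise is a complete real tree branching at every point. A product of geodesic lines in the $T_j$ is a convex flat. When Lemma 2.2 is applied to $n$ subsets of $W$, the resulting standard set lies in $W$, and so is a tree product.

**Step 2: orthants and atoms.** Fix $x\in W$. In Steps 2–4 we work with germs at $x$.

An *orthant* is the germ of an $n$-dimensional block in $W$ with corner $x$. It is the convex hull of its $n$ edges at $x$. Convex subsets of blocks are products of intervals, so two orthants meet in a common face.

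A *panel* is an $(n-1)$-dimensional face of an orthant. By Lemma 2.2 every orthant lies in a tree product, so every panel belongs to at least two orthants. A panel is *thin* if it belongs to exactly two, and *thick* otherwise. The *atom* $\mathfrak a(O)$ is the union of the orthants reachable from the orthant $O$ by successively crossing thin panels. Distinct atoms have no orthant in common.

Write $O=\alpha_1\times\dots\times\alpha_n$ in a tree product $T_1\times\dots\times T_n=hX_{\Lambda_1*\dots*\Lambda_n}$, where $ho=x$ and $\alpha_j$ is the germ of a segment of $T_j$. The *$j$-th panel* is the one omitting $\alpha_j$. Number the factors so that it is thin exactly when $j\le k$. Then $T_1,\dots,T_k$ are lines.

Inverting the generators in $\Lambda_j$ induces an isometry of $X$. Let $\rho_j$ be its conjugate by $h$. It fixes $x$ and preserves the tree product, so it preserves $W$ and the thinness of panels. It acts trivially on $T_l$ for $l\ne j$, and moves every direction of $T_j$ at $x$. For $j\le k$, the other orthant on the $j$-th panel is $\rho_jO$. It follows that
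$$\mathfrak a(O)=T_1\times\dots\times T_k\times\alpha_{k+1}\times\dots\times\alpha_n.\tag{2}$$

We also record the following fact.

(†) *If the $j$-th panel of $O$ is thick, there is a tree product $K_j$ whose $l$-th factor through $x$ contains $\alpha_l$ for every $l$, and whose $j$-th factor branches.*

To see this, take three orthants on the panel, including $O$. Apply Lemma 2.2 with $S_j$ consisting of one point near $x$ on each of their three edges outside the panel. For $l\ne j$, let $S_l$ be one point near $x$ on $\alpha_l$.

**Step 3: homeomorphisms preserve atoms.** Let $\Phi$ be a flat through $x$. It is a locally finite union of blocks, and those of dimension less than $n$ are nowhere dense in it. Subdividing at $x$, we see that its germ is a finite union of orthants.

Each panel of one of these orthants lies in a second one. Otherwise $\Phi$ would have boundary at interior points of that panel. Hence if $\Phi$ contains $O$, it contains $\mathfrak a(O)$. The germ of a finite intersection of flats is a finite union of faces, so if it has dimension $n$ then it contains an atom.

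Conversely, each atom (2) is such a germ. For each $j>k$, choose two products of lines in $K_j$ that contain $O$ and whose $j$-th lines meet in a ray from $x$. Their intersection contains no orthant on the $j$-th panel other than $O$.

Intersect all these flats with a product of lines $F\subset T_1\times\dots\times T_n$ containing $O$. The result is convex in $F$, so it is a product of intervals. It contains $\mathfrak a(O)$, and for $j>k$ it does not extend across the $j$-th panel. So its germ is $\mathfrak a(O)$.

The atoms are therefore exactly the minimal $n$-dimensional germs of finite intersections of flats. This description is topological.

**Step 4: homeomorphisms preserve cores.** The *sides* of the atom $\mathfrak a$ in (2) are obtained by collapsing one $\alpha_j$, $j>k$, to its initial point. The *core* of $\mathfrak a$ is the intersection of $\mathfrak a$ with all its sides. It is the germ of the standard set $T_1\times\dots\times T_k$, whose type is a clique.

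The $j$-th side equals $\mathfrak a\cap\rho_j\mathfrak a$. Conversely, let $\mathfrak a'$ be an atom such that $\mathfrak a\cap\mathfrak a'$ has dimension $n-1$. By convexity, this intersection is a product of intervals in (2) with exactly one degenerate factor, say the $j$-th. If $j\le k$, the atoms would share a thin panel and would be equal. So $j>k$, and the intersection lies in a side.

The sides are thus the maximal $(n-1)$-dimensional intersections of $\mathfrak a$ with other atoms. Hence every homeomorphism $f:X\to Y$ sends the cores of atoms of $W$ to the cores of atoms of $f(W)$.

**Step 5: the case where $W$ has a thin panel at some point.** Then some core is the germ of a standard set $E=T_1\times\dots\times T_k$ with $k\ge1$. Translations along $E$ are realised by elements of $G$ that preserve the tree product, and hence preserve $W$. So the germ of $E$ at each of its points is a core.

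Let $f:X\to Y$ be a homeomorphism. By Step 4, $f(E)$ agrees near each of its points with a standard copy of $\mathbb R^k$. By Lemma 2.1, two such copies sharing a nonempty relatively open set coincide. By connectedness, $f(E)$ is an open and closed subset of a single one, and so equals it. Thus $E$ is stable, and its type is a clique in $\Gamma_0$.

**Step 6: the case where $W$ has no thin panel at any point.** Consider tuples $(\Lambda_1,\dots,\Lambda_n)$ of nonempty, pairwise completely adjacent subsets of $\Gamma_0$. Fix one that is maximal under coordinatewise inclusion. Let $gX_{\Lambda_1*\dots*\Lambda_n}$ be the tree product given by (1).

We claim that $|\Lambda_j|\ge2$ for every $j$. Let $\alpha_l$ be the germ at $go$ of the ray defined by the powers of a product of all the generators in $\Lambda_l$. Every $\chi_v$ with $v\in\Lambda_l$ is nonconstant on $\alpha_l$. So (†) gives a tuple $(\Lambda_l')$ with $\Lambda_l\subset\Lambda_l'$ for all $l$ and $|\Lambda_j'|\ge2$. Maximality proves the claim.

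Let $f:X\to Y$ be a homeomorphism. All cores in $W$ are points, so the same holds in $f(W)$. Thus $f(W)$ has no thin panel, and the claim also holds for maximal tuples in its component $\Delta_0\subset\Delta$.

By (1) for $f(W)$ and Theorem 2.3(b), $f$ preserves medians on our tree product. It therefore preserves orthogonality at $go$ of points in different factors. Lemma 2.2 gives $f(gX_{\Lambda_j})\subset hY_{\Sigma_j}$ with $ho=f(go)$, and we may enlarge $(\Sigma_j)$ to a maximal tuple in $\Delta_0$. The same argument for $f^{-1}$ gives a tuple $(\Lambda_j'')$ with
$$gX_{\Lambda_j}\subset f^{-1}(hY_{\Sigma_j})\subset g''X_{\Lambda_j''}.$$
By maximality of $(\Lambda_j)$ and Lemma 2.1(b), these inclusions are equalities. So the edgeless graph $\Lambda_1$ is stable. ∎

## 5. The hull of a standard line

For $v\in\Gamma$, put
$$\Gamma_v=\{w:\operatorname{lk}(v)\subset\operatorname{st}(w)\}=\bigcap_{u\in\operatorname{lk}(v)}\operatorname{st}(u).$$

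**Theorem 5.1.** *The graph $\Gamma_v$ is the smallest subgraph containing $v$ that is stable in $X$. Either it is a clique, or it equals $Z*\Theta$, where $Z$ is a possibly empty clique and $\Theta$ is irreducible and contains $v$.*

*Proof.* Let $\Lambda$ be the intersection of the stable subgraphs containing $v$. It is stable, and $\Gamma_v\subset\Lambda$ by Lemma 3.1(b). No proper subgraph of $\Lambda$ containing $v$ is stable in $X_\Lambda$.

Put $Z=Z(\Lambda)$. By Theorem 2.4, $Z$ is stable in $X_\Lambda$, and so is $Z*\Theta$ for every irreducible factor $\Theta$ of $\Lambda$. Hence either $\Lambda=Z$, or $\Lambda=Z*\Theta$ with $v\in\Theta$.

In the second case we claim that $v$ is isolated in $\Theta$. Call a vertex of $\Theta$ *covered* if it lies in a proper subgraph $\Sigma\subset\Theta$ that is stable in $X_\Theta$. For such $\Sigma$, Theorem 2.4 shows that $Z*\Sigma$ is stable in $X_\Lambda$. So $v$ is not covered.

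Suppose that $u$ is covered by $\Sigma$, and that $u'\in\Theta\setminus\Sigma$ is adjacent to $u$. Work in $X_\Theta$, taking links in $\Theta$. By Lemma 3.1, the subgraphs $\Sigma'=\Sigma\cap\operatorname{lk}(u')$ and $\Sigma'\cup\Sigma'^\perp$ are stable. The latter is a join, since $u\in\Sigma'$ and $u'\in\Sigma'^\perp$. It is therefore proper, and $u'$ is covered.

So the covered vertices form a union of components of $\Theta$. If $v$ were not isolated, $\Theta$ would be neither a clique nor edgeless. Proposition 4.1 would then give a covered vertex in the component of $v$, a contradiction. This proves the claim.

In both cases, $\operatorname{lk}(v)\cap\Lambda\subset Z$. Now let $u\in\operatorname{lk}(v)$. If $u\in\Lambda$, then $u\in Z$, so $\Lambda\subset\operatorname{st}(u)$. If $u\notin\Lambda$, then $\Lambda\cap\operatorname{lk}(u)$ is stable and contains $v$, so again $\Lambda\subset\operatorname{st}(u)$. Hence $\Lambda\subset\Gamma_v$. ∎

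**From now on all standard sets contain $o$, and all homeomorphisms preserve base points.** The latter can be arranged by a translation. We write standard sets as $gX_\Lambda$ with $go=o$, and *line* means standard line through $o$.

The *hull* of a line $\ell=gX_v$ is $\hat\ell=gX_{\Gamma_v}$. It is the smallest stable set containing $\ell$. Indeed, if $K\supset\ell$ is stable, then $K\cap\hat\ell$ is stable with $v$ in its type, so it equals $\hat\ell$.

Standard sets $K,L$ *commute* if $P_K$ and $P_L$ commute elementwise a.s. For $K=gX_\Lambda$, put $\mathcal C(K)=gX_{Z(\Lambda)\cup\Lambda^\perp}$. By (P1) and Lemma 2.1(b), $L$ commutes with $K$ if and only if $L\subset\mathcal C(K)$.

**Lemma 5.2.**

(a) *If $K$ is stable and $f:X\to Y$ is a homeomorphism, then $f(\mathcal C(K))=\mathcal C(f(K))$. So $\mathcal C(K)$ is stable, and two stable sets commute if and only if their images do.*

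(b) *Two distinct lines commute if and only if their hulls commute.*

*Proof.* (a) The set $\mathcal C(K)$ consists of the points of $\mathcal N(K)$ that have the same coordinate as $o$ in each irreducible factor to which $K$ projects nontrivially. By Lemma 3.1(c), $f$ restricts to a homeomorphism $\mathcal N(K)\to\mathcal N(f(K))$. By Theorem 2.4, it respects this description.

(b) Suppose $m$ commutes with $\ell=gX_v$ and $m\ne\ell$. Then $m\subset gX_{\operatorname{lk}(v)}$, which lies in $\mathcal C(\hat\ell)$ by the definition of $\Gamma_v$. Since $\mathcal C(\hat\ell)$ is stable, it contains $\hat m$. The converse is clear. ∎

## 6. Proof of Theorem A

Fix a homeomorphism $f:X\to Y$, and put $Q_v=f(X_{\Gamma_v})$. These sets are stable. By Lemma 5.2, for distinct $u,v\in\Gamma$,
$$Q_u\text{ and }Q_v\text{ commute}\iff u\text{ and }v\text{ are adjacent}.\tag{3}$$

**Lemma 6.1.**

(a) *If $\Gamma_v$ is a clique, the number of lines with hull $Q_v$ equals the number of lines with hull $X_{\Gamma_v}$.*

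(b) *Suppose $\Gamma_v$ is not a clique. Let $R_1,\dots,R_r\subset Y$ be stable sets, none containing $Q_v$. Then infinitely many lines in $Q_v$ lie in no $R_j$.*

*Proof.* (a) Both $X_{\Gamma_v}$ and $Q_v$ are Euclidean, of the same dimension. Their standard subsets are coordinate subspaces, and one of dimension $d$ contains exactly $d$ lines.

The map $f$ gives a bijection between their proper stable subsets, preserving intersections and dimensions. By inclusion–exclusion, the number of lines lying in some proper stable subset is the same on both sides. The remaining lines are the ones to be counted.

(b) Write $\Gamma_v=Z*\Theta$ as in Theorem 5.1. By Theorem 2.4, $Q_v=hY_{Z'*\Theta'}$ with $Z'$ a clique and $\Theta'$ irreducible, and $f$ induces a homeomorphism between the irreducible factors.

No $R_j$ contains $hY_{\Theta'}$. Otherwise the stable set $f^{-1}(R_j\cap Q_v)$ would project onto $X_\Theta$, so its type would contain $v$. By Theorem 5.1 it would equal $X_{\Gamma_v}$, contrary to the hypothesis.

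It therefore suffices to find infinitely many lines in $Y_{\Theta'}$, no two of which lie in a common proper standard subset of $Y_{\Theta'}$.

The complement graph of $\Theta'$ is connected. Choose a closed walk $u_0,u_1,\dots,u_s,u_0$ in it that visits every vertex, and put $c=u_0u_1\cdots u_s$. The ray spelling $ccc\cdots$ is geodesic. Its consecutive hyperplanes do not cross, so its hyperplanes form a nested sequence.

By (P2), a standard coset whose stabiliser contains $c^ku_0c^{-k}$ and $c^lu_0c^{-l}$, where $0\le k<l$, is crossed by the two corresponding hyperplanes of the ray. It is then crossed by all the hyperplanes between them, so its type contains all of $\Theta'$. The lines $c^kY_{u_0}$, with $k\ge0$ and $c^k$ a constant sequence, are as required. ∎

We now choose distinct lines $m_v\subset Q_v$, one for each $v\in\Gamma$, such that for all distinct non-adjacent $u,v$:

(i) $m_v\not\subset\mathcal C(Q_u)$;

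(ii) $m_u$ and $m_v$ do not commute.

First treat the vertices $v$ for which $\Gamma_v$ is a clique. The lines $X_v$ are distinct, so by Lemma 6.1(a) we can choose distinct lines $m_v$ with $\hat m_v=Q_v$. Since $\mathcal C(Q_u)$ is stable, (3) gives (i) for these $v$ and all $u$. Lemma 5.2(b) and (3) give (ii) for pairs of these vertices.

Treat the remaining vertices one at a time. For the next vertex $v$, consider the following stable sets:

* $\mathcal C(Q_u)$, for every $u\ne v$ not adjacent to $v$;
* $\mathcal C(\hat m_u)$, for every such $u$ that has already been treated.

By (3), no set of the first kind contains $Q_v$. If $\mathcal C(\hat m_u)$ contained $Q_v$, then $m_u\subset\mathcal C(Q_v)$, contradicting (i) for $u$.

By Lemma 6.1(b), there is a line $m_v\subset Q_v$ that lies in none of these sets and differs from all earlier lines. It satisfies (i), and it satisfies (ii) with the earlier lines by Lemma 5.2(b). This completes the choice.

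If $u,v$ are adjacent, then $m_u,m_v$ commute by (3). Thus the lines $m_v$ are distinct, and two of them commute exactly when the corresponding vertices are adjacent.

The sequence $P_{m_v}$ consists of cyclic groups generated by vertices $s_{v,i}\in\Delta^e$. By Lemma 2.1(b), distinct lines give a.s. distinct vertices. There are finitely many pairs, so for $\omega$-almost every $i$ the map $v\mapsto s_{v,i}$ embeds $\Gamma$ as an induced subgraph of $\Delta^e$. Applying the same argument to $f^{-1}$ gives $\Delta\le\Gamma^e$. ∎

## 7. Proof of Theorem B

We may assume $|\Gamma|\ge2$. Transvections and non-inner partial conjugations have infinite order in $\operatorname{Out}(A_\Gamma)$. So, for every $v$, we have $\Gamma_v=\{v\}$, and $\Gamma\setminus\operatorname{st}(v)$ is connected and nonempty. In particular, the lines of Section 6 are $m_v=f(X_v)$, and they are stable.

**Claim.** *For a line $m\subset Y$, let $B=\{v\in\Gamma:m_v\text{ commutes with }m\}$. Then $\Gamma\setminus B$ is connected.*

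Put $K=f^{-1}(\hat m)$. By Lemma 5.2(a), $v\in B$ if and only if $K\subset X_{\operatorname{st}(v)}$. Choose $w$ in the type of $K$. Then $B\subset\operatorname{st}(w)$.

If $\operatorname{lk}(w)\subset B$, then $K\subset X_{\Gamma_w}=X_w$, so $w\in B$. Hence if $w\notin B$, it has a neighbour outside $B$. Moreover, every vertex of $\operatorname{lk}(w)$ has a neighbour in the connected graph $\Gamma\setminus\operatorname{st}(w)$. The claim follows.

Now let
$$D_{v,i}=\{g\in A_\Delta: g^{-1}s_{v,i}\,g\text{ is a standard generator}\}.$$
This is a standard coset at negligible distance from the identity, and its stabiliser is the centraliser of $s_{v,i}$. By (P1), the cosets of adjacent vertices intersect a.s.

Suppose that $D_{u,i}$ and $D_{v,i}$ are a.s. disjoint, and choose a hyperplane $H_i$ separating them. It passes at negligible distance from the identity, so the labels of the $H_i$ define a line $m$ through $o$. Let $B$ be as in the claim.

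By (P2), $H_i$ a.s. crosses $D_{t,i}$ exactly when $t\in B$. So $u,v\notin B$. By the claim, the union of the $D_{t,i}$ with $t\notin B$ is connected. It is not crossed by $H_i$, yet it contains $D_{u,i}$ and $D_{v,i}$. This is a contradiction.

So a.s. the convex sets $D_{v,i}$ intersect pairwise. By the Helly property they have a common point $g$. The map $v\mapsto g^{-1}s_{v,i}\,g$ shows that $\Gamma\le\Delta$. If $\operatorname{Out}(A_\Delta)$ is also finite, then $\Delta\le\Gamma$ as well, and so $\Gamma\cong\Delta$. ∎

## 8. Failure of the converse

It is observed in [CR, §5] that mutual embeddability in extension graphs does not imply quasi-isometry in general. The main theorem of [CR] states that it does within each of its three classes. That statement needs correcting for two of them.

**Triangle-built graphs.** These are the graphs with no induced square and no induced path of length three. Let $\Gamma$ be the disjoint union of a triangle and an edge, and let $\Delta$ be the disjoint union of two triangles. Then $\Gamma\le\Delta\le\Gamma^e$, since $\Gamma^e$ has infinitely many triangle components.

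By Step 1 of Section 4, every cone of $A_\Gamma$ has a piece with $n=2$, while every piece of a cone of $A_\Delta$ has $n=3$. So the cones are not homeomorphic, and the groups are not quasi-isometric. Joining one vertex to each graph gives connected triangle-built examples, by Theorem 2.4. This also disproves the "if" direction of the question on asymptotic cones in [CR, §5].

**2-trees.** Let $\Gamma$ be a triangle $abc$ together with vertices $a',b',c'$ joined to the edges $bc,ca,ab$ respectively. Let $\Delta$ be obtained by adding a vertex joined to $a'$ and $b$. Both are 2-trees.

In the double of $\Gamma$ along $\operatorname{st}(a')$, the vertices $a,b,c,b',c'$ and the second copies of $a,c'$ induce $\Delta$. So $\Gamma\le\Delta\le\Gamma^e$.

Consider the coloured trees associated with these graphs in [BJN]. The only face vertex for $\Gamma$ has neighbours of three colours, while one face vertex for $\Delta$ has neighbours of only two. So the trees are not bisimilar under any permutation of the piece colours. By [BJN, Theorem 1.1], the groups are not quasi-isometric.
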